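\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,esint}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theorem*}{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Unique Continuation at Infinity in Random Media]{Unique Continuation at Infinity and a Runge Theorem for Random Conductances and Percolation Clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study harmonic functions for independent random conductances on $\Z^d$, $d\geq 2$, including the supercritical percolation cluster. We show that, almost surely, every function which is harmonic outside a finite set and decays faster than all powers has finite support. We also determine the fastest decay that can be achieved with a given number of point sources: It is the one predicted by counting multipole moments. As a consequence, every harmonic function agrees on a ball of radius $r$ with a harmonic function of polynomial growth of order $Cr$. Furthermore, we identify up to density zero the edges on which the gradient of a decaying solution vanishes, which answers a question of Bou-Rabee, Cooperman, and Dario. The proofs combine large-scale regularity with a counting argument for the resampling of a single edge. No continuity of the law of the conductances is needed.
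\end{abstract}

\maketitle

\section{Introduction}

A harmonic function which is defined outside a ball of $\R^d$ and tends to zero at infinity is determined by its multipole expansion. In particular, it vanishes if it decays faster than every power of $|x|$. The dual statement is the Runge property: Harmonic polynomials are dense among all harmonic functions. Both facts are usually derived from analyticity, and ellipticity alone is no substitute. Indeed, for $d\geq 3$ even weak unique continuation fails for divergence-form equations with H\"older continuous coefficients \cite{Miller}.

In this paper we ask whether these principles hold for the operator
\begin{align}
\label{Operator}
Lu(x):=\sum_{y:\,|y-x|=1} a(\{x,y\})\,\big(u(x)-u(y)\big)
\end{align}
with random conductances $a$ on the edges of $\Z^d$. On a graph, every finitely supported function is harmonic outside a finite set. Unique continuation at infinity should therefore mean that there are no other rapidly decaying solutions.

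The large-scale behavior of $L$ does not decide this question, as the following example shows. In $\Z^3$ with unit conductances, consider the strip $\Z\times\{-1,0,1\}\times\{0\}$ and remove all edges which join one of its two outer rows to a vertex outside the strip. Repeat this with period $5$ in the second and third coordinate. The resulting graph is connected and periodic. Nevertheless, the function given by
\begin{align*}
u(n,\pm1,0):=\pm\Big(\frac{3-\sqrt5}{2}\Big)^{|n|}
\end{align*}
and by $u:=0$ elsewhere is harmonic except at two points, decays exponentially, and has infinite support. A percolation cluster contains arbitrarily long pieces of such strips.

Throughout the paper we make the following assumptions:
\begin{itemize}
\item The dimension is $d\geq2$. The conductances $a(e)$ are independent and identically distributed, with values in $\{0\}\cup[\lambda,1]$ for some $\lambda>0$.
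\item The open edges, i.\,e.\ those with $a(e)>0$, are supercritical: $\PP[a(e)>0]>p_c(d)$. We denote their infinite cluster by $\C$ and regard $L$ as an operator on functions $\C\to\R$.
\item The law of $a(e)$ is not a Dirac mass.
\end{itemize}
The main examples are Bernoulli bond percolation with $p_c<p<1$ and the two-phase medium with values $\lambda$ and $1$. Let
\begin{align*}
N_k:=\binom{k+d-1}{d-1}+\binom{k+d-2}{d-1}
\end{align*}
be the dimension of the space of harmonic polynomials on $\R^d$ of degree at most $k$. In short, our result on decay reads as follows.

\begin{theorem*}
Almost surely, the following holds for all $k\geq0$: If $u:\C\to\R$ is harmonic except at $N_k$ or fewer points and $u(x)=o(|x|^{2-d-k})$, then $u$ has finite support. With $N_k+1$ points the assertion is false.
\end{theorem*}

Disorder thus makes the equation more rigid than it is for constant coefficients. On the full lattice, a $k$-th difference of the Green function decays like $|x|^{2-d-k}$ and needs only $k+1$ sources. In the random medium, the same decay requires more than $N_{k-1}$ sources, a number of order $k^{d-1}$. By duality we obtain a Runge theorem in which the approximation is exact.

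\begin{theorem*}
Almost surely, every harmonic function on $\C$ agrees on any given ball of radius $r\geq1$ with a harmonic function that grows at most like $|x|^{C(d)r}$.
\end{theorem*}

Neither statement involves a random minimal radius.

Let us review what was known. Solutions of polynomial growth are well understood. For periodic coefficients they were classified by Avellaneda and Lin \cite{AL}. On the percolation cluster, Benjamini, Duminil-Copin, Kozma, and Yadin \cite{BDKY} treated linear growth, building on the estimates of Barlow \cite{Barlow}. The large-scale regularity theory of Armstrong and Smart \cite{AS}, Gloria, Neukamm, and Otto \cite{GNO}, and Fischer and Otto \cite{FO} was carried over to our setting by Armstrong and Dario \cite{AD}, who showed that the solutions of growth order $k$ form a space of dimension $N_k$. Bella, Giunti, and Otto \cite{BGO} developed a theory of multipoles in random media, based on the pairing between decaying and growing solutions. These results describe a decaying solution once some moment is known to be nonzero. They do not exclude that all moments vanish.

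Unique continuation on large scales has been studied for periodic equations by Lin and Shen \cite{LS} and by Armstrong, Kuusi, and Smart \cite{AKS}. On periodic graphs, finiteness of the support of decaying solutions is tied to the irreducibility of the Fermi surface; see Kuchment and Vainberg \cite{KV} and the counterexamples of Shipman \cite{Shipman}, which like the example above rest on a symmetry. The theorems of Buhovsky, Logunov, Malinnikova, and Sodin \cite{BLMS} and of Bou-Rabee, Cooperman, and Ganguly \cite{BCG} are specific to the plane.

The work closest to ours is that of Bou-Rabee, Cooperman, and Dario \cite{BCD}. Among other results, they prove that on the two-dimensional percolation cluster a function with integer-valued Laplacian and decay $o(|x|^{-1})$ has finite support \cite[Theorem~1.3]{BCD}. Their proof uses planarity. From their paper we take the idea of changing a single edge and controlling the effect by quantitative homogenization. Integer-valued sources form a countable set, so that the source may be fixed before the medium is sampled. The difficulty in our setting is that a real source may be tuned to the medium, and any finite number of moments can be cancelled in this way.

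For $d>2$, \cite[Problem~1.6]{BCD} asks for a proof that a decaying real-valued function which is harmonic outside a finite set, and whose gradient vanishes on a set of edges of positive density, has finite support. Some edges must be discounted in this question: The dangling ends of the cluster have positive density and carry no current. Theorem~\ref{Critical} below shows that the assertion is true once one discounts the edges on which the gradient of every harmonic function vanishes.

\smallskip
{\bf Notation.} We write $B_r(z)$ for the open Euclidean ball and $B_r:=B_r(0)$. Edges are oriented as $e=(x,y)$, with $y-x$ a vector of the standard basis, and $x$ is called the base point. The (lower) density of a set of edges is the (lower) limit of $|B_R|^{-1}$ times the number of its edges with base point in $B_R$. If $x,y\in\C$, we set $\nabla u(e):=u(y)-u(x)$ and $\chi_e:=\mathbf{1}_{\{y\}}-\mathbf{1}_{\{x\}}$, whether or not $e$ is open. An \emph{edge of $\C$} is an open edge with endpoints in $\C$. A function $u$ is \emph{harmonic} at $x$ if $Lu(x)=0$. We abbreviate
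\begin{align*}
\la f,u\ra&:=\sum_{x\in\C}f(x)u(x), &
\|u\|_{r,z}&:=\Big(r^{-d}\sum_{x\in\C\cap B_r(z)}|u(x)|^2\Big)^{1/2},\\
\En(u,v)&:=\sum_{e}a(e)\nabla u(e)\nabla v(e), &
M_R(u)&:=\max_{x\in\C,\ R/2\leq|x|\leq4R}|u(x)|,
\end{align*}
the sum in $\En$ running over the edges of $\C$. The space of harmonic functions $\psi$ on $\C$ with $\psi(x)=O(|x|^k)$ is denoted by $\A_k$, and $\A_{-1}:=\{0\}$. The symbol $\lesssim$ allows constants depending on $d$, on the law of $a(e)$, and on the integers $k$ and $m$ under consideration. Unless stated otherwise, constants named $C$ and $c$ may in addition depend on the medium and on the functions involved, but not on the scale.

\section{Main Results}

A \emph{source} is a finitely supported function $f$. It is \emph{neutral} if $\sum_x f(x)=0$. We call a source on $\C$ \emph{non-radiating} if $f=Lw$ for a finitely supported $w$, and \emph{radiating} otherwise. The numbers $\la f,\psi\ra$ with $\psi\in\A_k$ are its multipole moments. A non-radiating source annihilates every harmonic function, since $\la Lw,\psi\ra=\la w,L\psi\ra$.

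Our first theorem states that this is the only source of linear relations beyond those forced by dimension. To treat growing and decaying solutions at once, we define for a finite-dimensional space $G$ of sources
\begin{align*}
\A_k(G):=\big\{\psi+u:\ \psi\in\A_k,\ Lu\in G,\ u(x)\to0\text{ as }|x|\to\infty\big\}.
\end{align*}

\begin{theorem}
\label{Rank}
Let $k\geq0$, and let $F$ and $G$ be deterministic finite-dimensional spaces of sources on $\Z^d$, those in $F$ being neutral. Almost surely on the event that all these sources are supported in $\C$, at least one of the following assertions holds:
\begin{itemize}
\item[i)] Every $f\in F$ which annihilates $\A_k(G)$ is non-radiating.
\item[ii)] Every $v\in\A_k(G)$ which is annihilated by $F$ is constant outside a finite set.
\end{itemize}
In particular, if $F_0$ denotes the space of non-radiating sources in $F$, the pairing $F\times\A_k\to\R$ has rank $\min\{\dim F/F_0,\,N_k-1\}$.
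\end{theorem}

Although the space $F$ is fixed in advance, the theorem covers all of its elements, including those which depend on the medium. This yields unique continuation at infinity with the optimal order.

\begin{theorem}
\label{Continuation}
Almost surely, the following holds for all $k\geq0$ and all functions $u:\C\to\R$ which tend to zero at infinity:
\begin{itemize}
\item[i)] If $Lu$ is supported on at most $N_k$ points, then either $u$ has finite support or
\begin{align*}
\liminf_{R\to\infty}R^{d-2+k}M_R(u)>0.
\end{align*}
\item[ii)] If $u$ is harmonic outside some ball of radius $r\geq1$ and $u(x)=O(|x|^{-C(d)r})$, then $u$ has finite support. Here $C(d)$ depends only on the dimension.
\end{itemize}
Moreover, for every $k$ there is a function $u$ of infinite support with $u(x)=O(|x|^{1-d-k})$ for which $Lu$ is supported on at most $N_k+1$ points.
\end{theorem}

Call an edge $e$ of $\C$ \emph{idle} if $\nabla\psi(e)=0$ for every harmonic function $\psi$ on $\C$.

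\begin{theorem}
\label{Critical}
Almost surely, the following holds. Let $u:\C\to\R$ be harmonic outside a finite set, tend to zero at infinity, and have infinite support. Then the set of edges of $\C$ with $\nabla u(e)=0$ differs from the set of idle edges by a set of density zero. The edges of $\C$ with $\nabla u(e)\neq0$ have a positive density, which is deterministic and independent of $u$.
\end{theorem}

We next state the dual form of Theorem~\ref{Continuation}.

\begin{corollary}
\label{Runge}
Almost surely, the following holds for every harmonic function $v$ on $\C$, of arbitrary growth. For each $k$ and each $K\subset\C$ with $|K|\leq N_k$ there is $\psi\in\A_k$ with $\psi=v$ on $K$. For each ball $B_r(z)$ with $r\geq1$ there are $k\leq C(d)r$ and $\psi\in\A_k$ with $\psi=v$ on $\C\cap B_r(z)$.
\end{corollary}

If no edge is closed, non-radiating sources are easy to recognize, and level sets turn out to be finite.

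\begin{corollary}
\label{Level}
Suppose in addition that $\PP[a(e)>0]=1$. Then almost surely:
\begin{itemize}
\item[i)] Let $v=\psi+u$, where $\psi\in\A_k$, $u$ tends to zero at infinity, and $Lu$ is supported on $m\geq0$ points. Unless $v$ is constant outside a finite set, it takes each value at most $(N_k+m-1)^{2^{d-1}}$ times.
\item[ii)] The linear dependence on $r$ in Theorem~\ref{Continuation} ii) and in Corollary~\ref{Runge} is optimal.
\end{itemize}
\end{corollary}

\subsection{Strategy for the proof of Theorem \ref{Rank}}
We use the following known results.

\begin{proposition}
\label{Input}
There are exponents $\delta,\gamma\in(0,1)$ and a stationary field $\X(z)\geq2$, $z\in\Z^d$, given by a function of the medium seen from $z$, with $\PP[\X(z)>t]\lesssim\exp(-t^\gamma)$, such that almost surely the following holds for all $z\in\Z^d$ and $k\geq0$:
\begin{itemize}
\item[a)] We have $\dim\A_k=N_k$. For every harmonic polynomial $p$ of degree at most $k$ there is $\psi\in\A_k$ with
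\begin{align*}
\|\psi-p\|_{r,z}\lesssim r^{-\delta}\sup_{B_r(z)}|p|\qquad\text{for all }r\geq\X(z).
\end{align*}
Conversely, every $\psi\in\A_k$ satisfies this bound for some such $p$.
\item[b)] If $R\geq2\X(z)$ and $v$ is harmonic in $\C\cap B_R(z)$, there is $\psi\in\A_k$ with
\begin{align*}
\|v-\psi\|_{r,z}\lesssim\Big(\frac rR\Big)^{k+1}\|v\|_{R,z}\qquad\text{for all }r\in[\X(z),R/2].
\end{align*}
\item[c)] For $r\geq\X(z)$ we have $|\C\cap B_r(z)|\gtrsim r^d$ and, with a deterministic $C_0\geq1$,
\begin{align*}
\inf_{b\in\R}\|v-b\|_{r,z}\lesssim r^{1-d/2}\Big(\sum_{e\subset B_{C_0r}(z)}a(e)|\nabla v(e)|^2\Big)^{1/2}\qquad\text{for all }v:\C\to\R.
\end{align*}
\end{itemize}
\end{proposition}

Parts a) and b) are \cite[Theorem~2]{AD}, applied at each center; the homogenized matrix is scalar by lattice symmetry. In \cite{AD}, growth is measured in the square mean. By a) and Lemma~\ref{Pointwise} i) below, this gives the same spaces $\A_k$. Part c) consists of the volume bound of \cite{PP} and the weak Poincar\'e inequality of \cite[Section~2]{Barlow}, transferred to Euclidean balls by \cite{AP}.

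For large $R$ we set
\begin{align*}
s_R:=(\log R)^{2/\gamma},\qquad \Omega_R:=\{\X\leq s_R\text{ on }\Z^d\cap B_{10R}\}.
\end{align*}
Then $\PP[\Omega_R^c]$ decays faster than every power of $R$. By the Borel--Cantelli lemma, applied to integer $R$ and slightly larger balls, almost surely $\Omega_R$ holds for all large $R$. We call a medium \emph{regular} if it has this property, has a unique infinite cluster, and satisfies a)--c).

By a), there is a harmonic map $\Phi:\C\to\R^d$ with $\|\Phi-x\|_{r,0}=o(r)$. By b) with $k=0$, it is unique up to an additive constant. Hence $\nabla\Phi$ is stationary, and for every $z$ there is $b_z\in\R^d$ with
\begin{align}
\label{Corrector}
\|\Phi-x-b_z\|_{r,z}\lesssim r^{1-\delta}\qquad\text{for all }r\geq\X(z).
\end{align}
We call an edge of $\C$ \emph{active} if $\nabla\Phi(e)\neq0$. Finally, $\A_k$ has a basis which depends measurably on the medium: Normalize it on the first set of $N_k$ points, in a fixed enumeration, to which $\A_k$ restricts bijectively. This makes all events below measurable.

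\smallskip
\noindent\textbf{Step 1: Moments and decay.}
The rate of decay of a solution is determined by its first nonvanishing moment. This is the duality of \cite{BGO}, which we prove in the form needed here.

\begin{lemma}
\label{Moments}
Let the medium be regular, let $f$ be a source on $\C$, and let $k\geq0$.
\begin{itemize}
\item[i)] If $f$ annihilates $\A_{k-1}$ and $d+k\geq3$, there is a unique $u_f$ with $Lu_f=f$ which tends to zero at infinity. It satisfies $u_f(x)=O(|x|^{2-d-k})$. For neutral $f$ and $g$ we have $\la f,u_g\ra=\la g,u_f\ra$. For an edge $e$ of $\C$, the function $u_e:=u_{\chi_e}$ satisfies $0\leq\nabla u_e(e)\leq1/a(e)$.
\item[ii)] If $f$ does not annihilate $\A_k$, every solution of $Lu=f$ satisfies $M_R(u)\geq cR^{2-d-k}$ for some $c>0$ and all large $R$.
\end{itemize}
\end{lemma}

In particular, $u_f$ exists for every source if $d\geq3$, and exactly for the neutral ones if $d=2$. By uniqueness, $u_f$ has finite support if and only if $f$ is non-radiating.

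\smallskip
\noindent\textbf{Step 2: Changing one conductance.}
Such a change is a perturbation of rank one. Formulas of the following kind are standard in quantitative homogenization; see \cite{GO,BCD}.

\begin{lemma}
\label{Change}
Let $a$ and $a'$ be regular media which differ only on an edge $e$ that is active for $a$. Set $t:=a'(e)-a(e)$, and mark objects belonging to $a'$ by a prime. Then $\C'=\C$. The map
\begin{align*}
Tv':=v'+t\,\nabla v'(e)\,u_e
\end{align*}
is an isomorphism $\A_k'(G)\to\A_k(G)$ for all $k\geq0$ and all finite-dimensional spaces $G$ of sources on $\C$. For every neutral source $f$ on $\C$ we have
\begin{align}
\label{RankOne}
\la f,Tv'\ra=\la f,v'\ra+t\,\nabla v'(e)\,\nabla u_f(e).
\end{align}
Furthermore, there is $\theta\in(0,1/\lambda]$ with
\begin{align}
\label{Theta}
\nabla(Tv')(e)=\theta\,\nabla v'(e),\qquad\nabla\Phi(e)=\theta\,\nabla\Phi'(e).
\end{align}
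\end{lemma}

We denote by $a^e$ the medium obtained by resampling $a(e)$ independently. It has the same law as $a$. Since this law is not degenerate, there is $q>0$ with
\begin{align}
\label{Resample}
\PP[a^e(e)\neq a(e)\mid a]\geq q.
\end{align}

\smallskip
\noindent\textbf{Step 3: Exclusion of infinite order.}
This is the main step. Suppose that a source $f$ on a set $K$ has vanishing moments, and change the conductance of an active edge $e$ with $\nabla u_f(e)\neq0$. By \eqref{RankOne}, in the new medium the values of a function $\psi'\in\A_k'$ on $K$ determine $\nabla\psi'(e)$. We show that a radiating source offers many edges to change, while in a typical medium only few edges are determined by $K$. In both counts we keep only edges on which $\nabla\Phi$ is not too small, as measured by
\begin{align*}
\tau_R:=s_R^{-2d^2}.
\end{align*}

\begin{lemma}
\label{Many}
For $R$ larger than a deterministic constant, the following holds in every regular medium in $\Omega_R$. If $f$ is a neutral radiating source supported in $\C\cap B_{R/2}$, there are at least $R^{3/4}$ edges $e$ of $\C$ in $B_R$ with $\nabla u_f(e)\neq0$ and $|\nabla\Phi(e)|\geq\tau_R/\lambda$.
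\end{lemma}

\begin{lemma}
\label{Few}
Let $m\geq2$. For $R$ larger than a deterministic constant depending on $m$, the following holds in every regular medium in $\Omega_R$. Let $V\subset\A_{m+1}$ be a subspace of codimension at most $m$. Let $Z$ be the set of edges $e$, open or closed, with endpoints in $\C\cap B_R$ such that $|\nabla\Phi(e)|\geq\tau_R$ and $\nabla\psi(e)=0$ for all $\psi\in V$. Then $|Z|\lesssim R^{1/4}$.
\end{lemma}

Comparing the two counts gives a first version of unique continuation.

\begin{proposition}
\label{FiniteOrder}
Almost surely, every source on $\C$ which annihilates all the spaces $\A_k$ is non-radiating.
\end{proposition}

\smallskip
\noindent\textbf{Step 4: From finite order to maximal rank.}
We say that $v$ has \emph{order} $\kappa$ if $v$ is harmonic outside a finite set and $cR^\kappa\leq M_R(v)\leq CR^\kappa$ for some $c,C>0$ and all large $R$. Apply Lemma~\ref{Moments} with the least $k$ for which $Lu$ does not annihilate $\A_k$, which exists by Proposition~\ref{FiniteOrder}. This shows that almost surely
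\begin{align}
\label{NegativeOrder}
\begin{gathered}
\text{every $u$ of infinite support which is harmonic outside a finite set}\\
\text{and tends to zero has a negative order.}
\end{gathered}
\end{align}
Such a function has nontrivial blow-down limits, and these control its gradient.

\begin{lemma}
\label{Density}
Almost surely, the active edges have a deterministic positive density, and the following holds for every $v$ of order $\kappa\neq0$. The active edges with $\nabla v(e)\neq0$ have positive lower density. If $\kappa<0$, the active edges with $\nabla v(e)=0$ have density zero.
\end{lemma}

If both alternatives of Theorem~\ref{Rank} fail, this lemma provides a positive density of edges whose resampling changes the rank of the pairing. This is impossible, because the influence of a distant edge on a fixed random variable tends to zero.

\section{The Multipole Moments Have Maximal Rank}

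We first record pointwise consequences of Proposition~\ref{Input}.

\begin{lemma}
\label{Pointwise}
In a regular medium the following estimates hold.
\begin{itemize}
\item[i)] Let $z\in\Z^d$, let $\X\leq s$ on $\Z^d\cap B_\rho(z)$ with $\rho\geq32s^d$, and let $v$ be harmonic in $\C\cap B_\rho(z)$. Then for $x,y\in\C\cap B_{\rho/32}(z)$
\begin{align*}
|v(x)-v(y)|\lesssim\frac{|x-y|+s^d}{\rho}\|v\|_{\rho,z},\qquad|v(x)|\lesssim\|v\|_{\rho,z}.
\end{align*}
\item[ii)] If $x,y\in\C$ and $\X(x),\X(y)\leq s$, then
\begin{align*}
|\Phi(x)-\Phi(y)-(x-y)|\lesssim s^d+|x-y|^{1-\delta}.
\end{align*}
\item[iii)] Let $e$ have both endpoints in $\C$ and base point $z$. Let $\rho\geq2\X(z)$ and let $v$ be harmonic in $\C\cap B_\rho(z)$. Then for every affine function $P$ with slope $\xi$
\begin{align*}
|\nabla v(e)-\xi\cdot\nabla\Phi(e)|\lesssim\X(z)^d\big(\rho^{-1}\|v-P\|_{\rho,z}+|\xi|\rho^{-\delta}\big).
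\end{align*}
\end{itemize}
\end{lemma}

\begin{proof}
For i), part b) of Proposition~\ref{Input} with $k=0$ in $B_{\rho/2}(x)$ gives a constant $c_x$ with
\begin{align*}
\|v-c_x\|_{r,x}\lesssim\frac r\rho\|v\|_{\rho,z}\qquad\text{for }s\leq r\leq\rho/4,
\end{align*}
and likewise a constant $c_y$. The choice $r=s$ yields $|v(x)-c_x|\lesssim s^{d/2+1}\rho^{-1}\|v\|_{\rho,z}$; note that $d/2+1\leq d$. For $r=|x-y|+s$ we have $2r\leq\rho/4$ and $B_r(x)\subset B_{2r}(y)$. The volume bound in c) therefore gives $|c_x-c_y|\lesssim(r/\rho)\|v\|_{\rho,z}$. This proves the first estimate. The second follows, since by the volume bound $|v|\lesssim\|v\|_{\rho,z}$ at some point of $\C\cap B_{\rho/32}(z)$.

For ii), the same two choices of $r$ in \eqref{Corrector} give $|\Phi(x)-x-b_x|\lesssim s^d$, the same bound at $y$, and $|b_x-b_y|\lesssim(|x-y|+s)^{1-\delta}$.

For iii), the function $w:=v-P(0)-\xi\cdot(\Phi-b_z)$ is harmonic in $\C\cap B_\rho(z)$. By \eqref{Corrector} we have $\|w\|_{\rho,z}\lesssim\|v-P\|_{\rho,z}+|\xi|\rho^{1-\delta}$. Part b) with $k=0$ and $r=\X(z)\geq2$ gives $|\nabla w(e)|\lesssim\X(z)^{d/2+1}\rho^{-1}\|w\|_{\rho,z}$.
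\end{proof}

\subsection{Step 1 -- Upper and lower bounds on the decay}

\begin{proof}[Proof of Lemma \ref{Moments}]
Uniqueness in i) follows from the maximum principle. Let $D$ be the Hilbert space of functions with $\En(w,w)<\infty$, modulo constants. For $R\geq\X(0)$, the Poincar\'e inequality provides a representative of $w\in D$ with
\begin{align}
\label{Representative}
\|w\|_{R,0}\lesssim R^{1-d/2}\En(w,w)^{1/2}.
\end{align}
If $k\geq1$, then $f$ is neutral and $\la f,w\ra$ does not depend on the representative. If $k=0$, then $d\geq3$. In this case the averages of $w$ over $\C\cap B_r$ and $\C\cap B_{2r}$ differ by $\lesssim r^{1-d/2}\En(w,w)^{1/2}$, so the dyadic averages converge. We then use the representative with limit zero, which satisfies \eqref{Representative} for all $R\geq\X(0)$.

In both cases $w\mapsto\la f,w\ra$ is continuous on $D$. Hence there is $u\in D$ with $\En(u,w)=\la f,w\ra$ for all $w\in D$, and in particular $Lu=f$. For neutral sources, the symmetry claimed in i) is the symmetry of $\En$. For $f=\chi_e$ we have $\nabla u(e)=\En(u,u)\geq a(e)|\nabla u(e)|^2$, which gives the bounds on $\nabla u_e(e)$.

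We turn to the decay. Let $g:=\nabla u$ on the edges of $\C$ without an endpoint in $B_R$, and $g:=0$ on the others. Set $I_R:=\sum_ea\,g^2$. Let $w\in D$ solve $\En(w,\zeta)=\sum_ea\,g\,\nabla\zeta$ for all $\zeta\in D$. Then $w$ is harmonic in $\C\cap B_R$, we have $\En(w,w)\leq I_R$, and
\begin{align*}
I_R=\En(w,u)=\la f,w\ra.
\end{align*}
For large $R$ we claim that $|\la f,w\ra|\leq CR^{-k}\|w\|_{R,0}$. If $k\geq1$, subtract from $w$ the element of $\A_{k-1}$ given by Proposition~\ref{Input} b), and use that estimate on a fixed ball containing $\supp f$. If $k=0$, use Lemma~\ref{Pointwise} i). Together with \eqref{Representative}, this yields
\begin{align*}
I_R^{1/2}\leq CR^{1-d/2-k}.
\end{align*}
For large $z\in\Z^d$ set $\rho:=|z|/(4C_0)$. The Poincar\'e inequality and the bound on $I_{|z|/2}$ give $\inf_b\|u-b\|_{\rho,z}\leq C|z|^{2-d-k}$. By Lemma~\ref{Pointwise} i), the oscillation of $u$ on $\C\cap B_{\rho/32}(z)$ obeys the same bound. The annulus $\{R\leq|x|\leq4R\}$ is connected, and every ball of radius $s_R$ centered at one of its lattice points meets $\C$. Chaining a bounded number of overlapping balls, we see that the oscillation of $u$ on this annulus is at most $CR^{2-d-k}$. As $d+k\geq3$, these bounds are summable over dyadic $R$. Thus $u$ tends to a constant at the asserted rate, and subtracting it gives $u_f$.

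For ii), choose $\psi\in\A_k$ with $\la f,\psi\ra\neq0$. Let $\eta$ be a cutoff with $\eta=1$ on $B_R$, $\eta=0$ outside $B_{2R}$, and $|\nabla\eta|\lesssim1/R$. Write $\bar u(e)$ for the mean of $u$ over the endpoints of $e$. For large $R$,
\begin{align*}
\la f,\psi\ra=\la Lu,\eta\psi\ra-\la L\psi,\eta u\ra=\sum_ea\,\nabla\eta\,\big(\bar\psi\,\nabla u-\bar u\,\nabla\psi\big).
\end{align*}
For $v=u$ and $v=\psi$, the Caccioppoli inequality in the annulus $\{R/2\leq|x|\leq4R\}$ gives $\sum_{e:\nabla\eta(e)\neq0}a|\nabla v|^2\lesssim R^{d-2}M_R(v)^2$. By the Cauchy--Schwarz inequality,
\begin{align*}
|\la f,\psi\ra|\lesssim R^{d-2}M_R(\psi)M_R(u)\leq CR^{d-2+k}M_R(u).
\end{align*}
This proves ii).
\end{proof}

\subsection{Step 2 -- The effect of a single edge}

\begin{proof}[Proof of Lemma \ref{Change}]
The identity $\C'=\C$ is clear if $a'(e)>0$. Let $a'(e)=0$ and suppose that removing $e$ disconnects $\C$. Since $a'$ has only one infinite cluster, one of the two pieces is finite. Summing $L\Phi=0$ over that piece gives $a(e)\nabla\Phi(e)=0$, although $e$ is active. Hence $\C'=\C$ in this case too.

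We have $L'v'=Lv'+t\nabla v'(e)\chi_e$, and therefore
\begin{align*}
L(Tv')=L'v'.
\end{align*}
As $Tv'-v'$ tends to zero at infinity, $T$ maps $\A_k'(G)$ into $\A_k(G)$. If $Tv'=0$, then $L'v'=0$ and $v'$ tends to zero, so $v'=0$. By Lemma~\ref{Moments}, both spaces have dimension $N_k+\dim G$, where for $d=2$ the space $G$ is to be replaced by its subspace of neutral sources. Thus $T$ is an isomorphism.

Formula \eqref{RankOne} follows from $\la f,u_e\ra=\la\chi_e,u_f\ra=\nabla u_f(e)$. The first identity in \eqref{Theta} holds with $\theta:=1+t\nabla u_e(e)$. Since $-a(e)\leq t\leq1-a(e)$, Lemma~\ref{Moments} gives $0\leq\theta\leq1/a(e)\leq1/\lambda$. By the uniqueness of $\Phi$, the difference $T\Phi'-\Phi$ is constant. This gives the second identity, and $\theta\neq0$ because $e$ is active.
\end{proof}

\subsection{Step 3 -- The two counting estimates}

\begin{proof}[Proof of Lemma \ref{Many}]
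Write $u:=u_f$ and $s:=s_R$. We first note that $\nabla u\neq0$ on infinitely many edges of $\C$. Otherwise, removing these edges would leave finitely many components, with $u$ constant on each and zero on the infinite ones. Then $u$ would have finite support.

Choose an edge of $\C$ outside $B_R$ with $\nabla u\neq0$. Label its endpoints $x,y$ so that $|u(x)|\geq|u(y)|$. Changing the sign of $f$ if necessary, we have $u(x)>0$ and $u(x)>u(y)$. If $u$ is harmonic at $x$, some open edge leads from $x$ to a vertex with a strictly larger value. Repeating this argument, we obtain an open path along which $u$ strictly increases. The set $\{u\geq u(x)\}$ is finite, so the path reaches $\supp f$. We follow it backwards from $\supp f$ and stop just before it first leaves $B_R$. The result is a self-avoiding open path in $B_R$, from $B_{R/2}$ to a point of norm at least $R-1$, with $\nabla u\neq0$ on all its edges.

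Set $\sigma:=s^{2d}$. Cut the path into consecutive pieces, ending each piece when it first reaches distance $\sigma$ or more from its initial point. For large $R$, the number of complete pieces is at least
\begin{align*}
\frac{R/2-1-\sigma}{\sigma+1}\geq R^{3/4}.
\end{align*}
By Lemma~\ref{Pointwise} ii), the values of $\Phi$ at the two ends of a complete piece differ by at least $\sigma/2$. Being self-avoiding, the piece has $\lesssim\sigma^d$ edges. One of them therefore satisfies $|\nabla\Phi(e)|\gtrsim\sigma^{1-d}=\sigma\tau_R$, which implies $|\nabla\Phi(e)|\geq\tau_R/\lambda$ for large $R$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Few}]
Set $s:=s_R$, $\Lambda:=m^8$, and $\ell_0:=R^{1/(8d)}$.

\smallskip
\noindent{\bf Part 1}: Interpolation by harmonic polynomials.
Let $y_0,\ldots,y_m\in\R^d$ be distinct. We claim that the gradients at these points of a harmonic polynomial of degree at most $m+1$ can be prescribed arbitrarily. Fix $j$ and a unit vector $\alpha$ with $\alpha\cdot(y_i-y_j)\neq0$ for $i\neq j$. Choose a unit vector $\alpha'\perp\alpha$ and set $\zeta:=\alpha+\sqrt{-1}\,\alpha'$. There is a complex polynomial $g$ of degree $m+1$ with $g'(\zeta\cdot y_i)=\delta_{ij}$ for all $i$. Since $\zeta\cdot\zeta=0$, the polynomial $\operatorname{Re}g(\zeta\cdot y)$ is harmonic, and its gradient at $y_i$ is $\delta_{ij}\alpha$. The admissible vectors $\alpha$ span $\R^d$, which proves the claim.

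The configurations in $\overline{B_1}$ with mutual distances at least $1/\Lambda$ form a compact set. On this set, the surjective linear maps $p\mapsto(\nabla p(y_i))_i$ therefore have uniformly bounded right inverses.

\smallskip
\noindent{\bf Part 2}: Separated edges are independent.
Let $\ell\in[\ell_0,R]$ and $z\in\Z^d\cap B_R$. We claim that $Z$ does not contain $m+1$ edges $e_0,\ldots,e_m$ whose base points $x_i$ lie in $B_\ell(z)$ and have mutual distances at least $\ell/\Lambda$.

Suppose that it does, and set $\xi_i:=\nabla\Phi(e_i)/|\nabla\Phi(e_i)|$. By Part 1 and scaling, there are harmonic polynomials $p_j$ of degree at most $m+1$ with
\begin{align*}
\nabla p_j(x_i)=\delta_{ij}\xi_i,\qquad\sup_{B_{2\ell}(z)}\big(|p_j|+\ell^2|\nabla^2p_j|\big)\lesssim\ell.
\end{align*}
Proposition~\ref{Input} a) yields $\psi_j\in\A_{m+1}$ with $\|\psi_j-p_j\|_{2\ell,z}\lesssim\ell^{1-\delta}$. Let $\beta:=\delta/(d+2)$ and $\rho:=\ell^{1-\beta}$, so that $\rho\geq2s$ for large $R$. We apply Lemma~\ref{Pointwise} iii) at $x_i$, with $P$ the first-order Taylor polynomial of $p_j$ at $x_i$. This gives
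\begin{align*}
\big|\nabla\psi_j(e_i)-\delta_{ij}|\nabla\Phi(e_i)|\big|
\lesssim s^d\Big(\frac\rho\ell+\Big(\frac\ell\rho\Big)^{d/2+1}\ell^{-\delta}+\rho^{-\delta}\Big)\lesssim s^d\ell_0^{-\beta}.
\end{align*}
Both $s$ and $1/\tau_R$ are powers of $\log R$. For large $R$, the left-hand side is therefore less than $\tau_R/(m+1)$. The matrix $(\nabla\psi_j(e_i))_{ij}$ is then strictly diagonally dominant, hence invertible. So the $m+1$ functionals $\psi\mapsto\nabla\psi(e_i)$ are linearly independent on $\A_{m+1}$. They all vanish on $V$, which contradicts the bound on its codimension.

\smallskip
\noindent{\bf Part 3}: Iteration over scales.
Among the base points of $Z$ in $B_\ell(z)$, choose a maximal family with mutual distances at least $\ell/\Lambda$. By Part 2 it has at most $m$ elements. Thus these base points are covered by at most $m$ balls of radius $\ell/\Lambda$ with centers in $\Z^d\cap B_R$. We start from $B_R$ and repeat this until the radius drops below $\ell_0$. This takes at most $1+\log R/\log\Lambda$ steps and produces at most $mR^{1/8}$ balls. Each of them contains the base points of $\lesssim\ell_0^d=R^{1/8}$ edges.
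\end{proof}

\begin{proof}[Proof of Proposition \ref{FiniteOrder}]
Fix a finite set $K\subset\Z^d$ with $m:=|K|\geq2$. Let $W(a)$ be the space of sources supported in $K\cap\C$ which annihilate $\A_{m+1}$. They are neutral. Since there are countably many sets $K$, it suffices to show that the event
\begin{align*}
E:=\{W(a)\text{ contains a radiating source}\}
\end{align*}
has probability zero.

Let $R$ be large, with $K\subset B_{R/2}$. Let $Y_R(a)$ be the set of edges $e$ of $\C$ in $B_R$ such that $|\nabla\Phi(e)|\geq\tau_R/\lambda$ and $\nabla u_f(e)\neq0$ for some $f\in W(a)$. Let $Z_R(a)$ be the set $Z$ of Lemma~\ref{Few} for
\begin{align*}
V:=\{\psi\in\A_{m+1}:\psi=0\text{ on }K\cap\C\}.
\end{align*}
Suppose that $e\in Y_R(a)$, with corresponding source $f$, and that $a':=a^e$ differs from $a$. Both media are almost surely regular, so Lemma~\ref{Change} applies. If $\psi'\in\A_{m+1}'$ vanishes on $K\cap\C$, then \eqref{RankOne} reads
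\begin{align*}
0=\la f,T\psi'\ra=t\,\nabla\psi'(e)\,\nabla u_f(e).
\end{align*}
Hence $\nabla\psi'(e)=0$. By \eqref{Theta} we also have $|\nabla\Phi'(e)|\geq\lambda|\nabla\Phi(e)|\geq\tau_R$. This shows that $e\in Z_R(a^e)$.

By \eqref{Resample} and because $a^e$ has the law of $a$, we obtain $q\,\PP[e\in Y_R]\leq\PP[e\in Z_R]$. We sum over $e$ and use Lemmas~\ref{Many} and~\ref{Few}:
\begin{align*}
qR^{3/4}\,\PP[E\cap\Omega_R]\leq q\,\EE|Y_R|\leq\EE|Z_R|\lesssim R^{1/4}+R^d\,\PP[\Omega_R^c].
\end{align*}
Letting $R\to\infty$ gives $\PP[E]=0$.
\end{proof}

\subsection{Step 4 -- Blow-down limits and conclusion}

\begin{proof}[Proof of Lemma \ref{Density}]
Write $x_e$ for the base point of $e$. By the ergodic theorem, almost surely the measures
\begin{align}
\label{Empirical}
R^{-d}\sum_{e\text{ active}}\delta_{(x_e/R,\,\nabla\Phi(e),\,\X(x_e))}
\end{align}
converge vaguely on $\R^d\times\R^d\times\R$ to $dy\otimes\nu$, where $\nu$ is a deterministic finite measure. Let $\mu$ be the first marginal of $\nu$. Then $\mu(\{0\})=0$, and the active edges have density $\mu(\R^d)$. The measure $\mu$ gives positive mass to the complement of every hyperplane $\xi^\perp$, since otherwise $\xi\cdot\Phi$ would be constant. Likewise, $R^{-d}\sum_{x\in\C}\delta_{x/R}$ converges to a positive multiple of Lebesgue measure. We fix a regular medium with these properties, a function $v$ of order $\kappa\neq0$, and an arbitrary sequence $R_j\to\infty$.

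\smallskip
\noindent{\bf Part 1}: The blow-down limit.
Set $v_j(y):=R_j^{-\kappa}v(R_jy)$ for $y\in R_j^{-1}\C$. On compact subsets of $\R^d\setminus\{0\}$ the sets $R_j^{-1}\C$ become dense, the $v_j$ are bounded, and Lemma~\ref{Pointwise} i) gives $|v_j(y)-v_j(y')|\leq C|y-y'|+o(1)$. By the Arzel\`a--Ascoli argument, there is a continuous function $h$ on $\R^d\setminus\{0\}$ such that, along a subsequence, $v_j-h\to0$ locally uniformly. As $v$ has order $\kappa$, we have $|h(y)|\leq C|y|^\kappa$ and $h\not\equiv0$.

We show that $h$ is harmonic. Fix $y_0\neq0$ and $z_j\in\Z^d$ with $z_j/R_j\to y_0$, and set $r_j:=|y_0|R_j/4$. Proposition~\ref{Input} b) in $B_{2r_j}(z_j)$ gives $\psi_j\in\A_2$ with
\begin{align*}
\|v-\psi_j\|_{r,z_j}\leq C(r/R_j)^3R_j^\kappa\qquad\text{for }\X(z_j)\leq r\leq r_j.
\end{align*}
Let $p_j$ be the harmonic polynomial associated with $\psi_j$ by a) at the center $z_j$, and let $S_j:=\sup_{B_{r_j}(z_j)}|p_j|$. We have $|p_j|\geq S_j/2$ on a ball of radius comparable to $r_j$ inside $B_{r_j}(z_j)$. The volume bound therefore gives
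\begin{align*}
S_j\leq C\|p_j\|_{r_j,z_j}\leq CR_j^\kappa+Cr_j^{-\delta}S_j,
\end{align*}
so that $S_j\leq CR_j^\kappa$ for large $j$. Hence the polynomials $R_j^{-\kappa}p_j(R_j\,\cdot)$ have a limit point $p$, which is harmonic. Taking $r=\epsilon R_j$ and passing to the limit, we obtain
\begin{align*}
\Big(\fint_{B_\epsilon(y_0)}|h-p|^2\,dy\Big)^{1/2}\leq C\epsilon^3\qquad\text{for small }\epsilon>0.
\end{align*}
It follows that $h(y_0)=p(y_0)$ and $\fint_{B_\epsilon(y_0)}h\,dy=h(y_0)+o(\epsilon^2)$. By the Blaschke--Privalov theorem, a continuous function with this asymptotic mean-value property at every point is harmonic.

\smallskip
\noindent{\bf Part 2}: The gradient.
Fix $M>1$ and consider the active edges with $1/M<|x_e|/R_j<1$ and $\X(x_e)<M$. We apply Lemma~\ref{Pointwise} iii) to $R_j^{1-\kappa}v$, with $\rho=\epsilon R_j$ and with $P$ the first-order Taylor polynomial of $R_jh(\cdot/R_j)$ at $x_e$. For fixed small $\epsilon$, the resulting bound is $C\epsilon+o(1)$ as $j\to\infty$, with $C$ independent of $\epsilon$. Hence, uniformly over these edges,
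\begin{align*}
R_j^{1-\kappa}\nabla v(e)-\nabla h(x_e/R_j)\cdot\nabla\Phi(e)\to0.
\end{align*}
For large $j$, we thus have $\nabla v(e)\neq0$ whenever the atom of $e$ in \eqref{Empirical} lies in the open set
\begin{align*}
\big\{(y,\xi,s):\ 1/M<|y|<1,\ |\nabla h(y)\cdot\xi|>1/M,\ s<M\big\}.
\end{align*}
We let first $j\to\infty$ and then $M\to\infty$. The number $n_j$ of active edges with $x_e\in B_{R_j}$ and $\nabla v(e)\neq0$ then satisfies
\begin{align}
\label{LowerDensity}
\liminf_{j\to\infty}R_j^{-d}n_j\geq\int_{B_1}\mu\big(\{\xi:\nabla h(y)\cdot\xi\neq0\}\big)\,dy.
\end{align}

\smallskip
\noindent{\bf Part 3}: Conclusion.
The function $h$ is real-analytic on the connected set $\R^d\setminus\{0\}$. It is not constant, because $\kappa\neq0$. Hence $\nabla h\neq0$ almost everywhere, and the right-hand side of \eqref{LowerDensity} is positive.

Now let $\kappa<0$ and $\xi\neq0$. If $\xi\cdot\nabla h$ vanished identically, $h$ would be constant along every line of direction $\xi$ which avoids the origin. Since $h$ tends to zero at infinity, this would force $h\equiv0$. Therefore $\xi\cdot\nabla h\neq0$ almost everywhere. By Fubini's theorem, the right-hand side of \eqref{LowerDensity} equals $|B_1|\,\mu(\R^d)$, which accounts for all active edges. As the original sequence $R_j$ was arbitrary, both assertions follow.
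\end{proof}

\begin{proof}[Proof of Theorem \ref{Rank}]
If all sources in $F$ and $G$ are supported in $\C$, let
\begin{align*}
W(a)&:=\{f\in F:\la f,v\ra=0\text{ for all }v\in\A_k(G)\},\\
V(a)&:=\{v\in\A_k(G):\la f,v\ra=0\text{ for all }f\in F\},
\end{align*}
and set $n(a):=\dim W(a)$. Let $\Pi(a)$ be the set of active edges $e$ for which there are $f\in W(a)$ and $v\in V(a)$ with $\nabla u_f(e)\nabla v(e)\neq0$. If some source is not supported in $\C$, set $n(a):=-1$ and $\Pi(a):=\emptyset$.

\smallskip
\noindent{\bf Part 1}: The set $\Pi$ has lower density zero.
Let $e\in\Pi(a)$, with corresponding $f$ and $v$, and suppose that $a':=a^e$ differs from $a$. For $\tilde f\in W(a')$, formula \eqref{RankOne} becomes
\begin{align*}
\la\tilde f,Tv'\ra=t\,\nabla v'(e)\,\nabla u_{\tilde f}(e)\qquad\text{for all }v'\in\A_k'(G).
\end{align*}
Take $v'=T^{-1}v$. The left-hand side vanishes, and $\nabla v'(e)\neq0$ by \eqref{Theta}. Hence $\nabla u_{\tilde f}(e)=0$. Since $T$ is onto, the same formula now shows that $\tilde f\in W(a)$. Thus $W(a')$ is a subspace of $W(a)$ which does not contain $f$, and $n(a')<n(a)$. By \eqref{Resample},
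\begin{align*}
q\,\PP[e\in\Pi]\leq\PP[n(a^e)\neq n(a)].
\end{align*}
The random variable $n$ takes finitely many values. Outside an event of arbitrarily small probability, it therefore agrees with a function of finitely many conductances. So the right-hand side tends to zero as $e$ tends to infinity. By Fatou's lemma, $\Pi$ has lower density zero almost surely.

\smallskip
\noindent{\bf Part 2}: If both alternatives fail, $\Pi$ has positive lower density.
In this case there are a radiating $f\in W(a)$ and a function $v=\psi+u\in V(a)$, decomposed as in the definition of $\A_k(G)$, which is not constant outside a finite set. By \eqref{NegativeOrder}, $u_f$ has a negative order. If $\psi$ is constant, then $u$ has infinite support, and $v-\psi$ has a negative order as well.

If $\psi$ is not constant, let $\kappa\geq1$ be minimal with $\psi\in\A_\kappa$. The polynomial $p$ associated with $\psi$ by Proposition~\ref{Input} a) has degree exactly $\kappa$, for otherwise Lemma~\ref{Pointwise} i) would give $\psi\in\A_{\kappa-1}$. For large $R$ we thus have $|p|\geq cR^\kappa$ on a ball of radius $cR$ in $B_{2R}\setminus B_R$. By a) and the volume bound, $\psi$ has order $\kappa$, and so has $v$.

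In either case, Lemma~\ref{Density} shows that the active edges with $\nabla v\neq0$ have positive lower density, while those with $\nabla u_f=0$ have density zero. Hence $\Pi$ has positive lower density. By Part 1, this happens with probability zero.

For the last assertion, take $G=\{0\}$. In case i) the rank equals $\dim F/F_0$. In case ii) it equals $N_k-1$, because a harmonic function which is constant outside a finite set is constant. The rank never exceeds either number.
\end{proof}

\section{Proofs of Theorems \ref{Continuation} and \ref{Critical} and of the Corollaries}

We apply Theorem~\ref{Rank} for all $k$ and all finite sets $K,K'\subset\Z^d$, with $F$ the space of neutral sources on $K$ and $G$ the space of all sources on $K'$. These are countably many choices. If $K'=\emptyset$ and $|K|\leq N_k$, then $\dim F\leq N_k-1$, so the rank equals $\dim F/F_0$. A source which annihilates $\A_k$ is neutral. Therefore, almost surely and for all $k$,
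\begin{align}
\label{Count}
\begin{gathered}
\text{every source on at most $N_k$ points of $\C$}\\
\text{which annihilates $\A_k$ is non-radiating.}
\end{gathered}
\end{align}
We also note that for $r\geq1$ the shell
\begin{align*}
S_r(z):=\{x\in\C:r-1\leq|x-z|\leq r+1\}
\end{align*}
has at most $C(d)r^{d-1}$ points, while $N_k\geq k^{d-1}/(d-1)!$. Hence
\begin{align}
\label{Shell}
|S_r(z)|\leq N_k\qquad\text{for some }k\leq C(d)r.
\end{align}

\begin{proof}[Proof of Theorem \ref{Continuation}]
For i), set $f:=Lu$. If $f$ does not annihilate $\A_k$, the lower bound is Lemma~\ref{Moments} ii). Otherwise \eqref{Count} gives $f=Lw$ with $w$ finitely supported, and $u=w$ by the maximum principle.

For ii), let $u$ be harmonic outside $B_r(z)$ and replace it by zero in $B_r(z)$. The new function is harmonic outside $S_r(z)$. The assertion follows from i) and \eqref{Shell}, after enlarging $C(d)$.

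For the last assertion, note that $N_{k+1}\geq N_k+1$. Hence there are $N_k+1$ points of $\C$ whose evaluation functionals are linearly independent on $\A_{k+1}$. Since $\dim\A_k=N_k$, some source $f\neq0$ on these points annihilates $\A_k$. It does not annihilate $\A_{k+1}$ and is therefore radiating. By Lemma~\ref{Moments} i), $u_f$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Critical}]
An active edge is not idle. Conversely, let $e$ be an edge of $\C$ with $\nabla\Phi(e)=0$. The space $\A_1$ is spanned by the constants and the components of $\Phi$, so $\chi_e$ annihilates it. By \eqref{Count}, $u_e$ has finite support. For every function $v$ we then have
\begin{align}
\label{Idle}
\nabla v(e)=\la Lu_e,v\ra=\la u_e,Lv\ra.
\end{align}
In particular, $e$ is idle. So the idle edges are exactly the edges of $\C$ which are not active.

By \eqref{NegativeOrder} and Lemma~\ref{Density}, the active edges with $\nabla u(e)=0$ have density zero. It remains to consider idle edges with $\nabla u(e)\neq0$. By \eqref{Idle}, for such an edge $\supp u_e$ meets the finite set $\supp Lu$. For each integer $M$, all but finitely many of these edges therefore satisfy $\supp u_e\not\subset B_M(x_e)$. By the ergodic theorem, the density of the idle edges with the latter property tends to zero as $M\to\infty$. This proves the first assertion. The density in the second assertion is that of the active edges.
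\end{proof}

\begin{proof}[Proof of Corollary \ref{Runge}]
By \eqref{Count}, every source on $K$ which annihilates $\A_k$ also annihilates $v$. By linear algebra, $v|_K$ lies in $\A_k|_K$. For the second assertion take $K=S_r(z)$ and use \eqref{Shell}. The harmonic function $v-\psi$ vanishes on $S_r(z)$, hence on $\C\cap B_r(z)$ by the maximum principle.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Level}]
Now $\C=\Z^d$. Let $w\neq0$ be finitely supported and set $S:=\supp Lw$. Let $\omega$ be one of the $2d$ unit vectors of $\Z^d$. If $y$ maximizes $\omega\cdot y$ on $\supp w$, then $w(y+\omega)=0$, and $y$ is the only neighbor of $y+\omega$ in $\supp w$. Hence $y+\omega\in S$ and
\begin{align*}
\max_{x\in S}\omega\cdot x=1+\max_{y\in\supp w}\omega\cdot y.
\end{align*}
Every maximizer on the left is of the form $y+\omega$ with $y\in\supp w$. Consequently, no point of $S$ is a maximizer for two different directions $\omega$.

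Call a finite set \emph{monotone} if it can be ordered so that each coordinate is nonincreasing or nondecreasing. The last point of such a set is a maximizer for $d\geq2$ directions, and subsets of monotone sets are monotone. Thus no nonzero non-radiating source is supported on a monotone set. The same holds for subsets of the hyperplane $\{x_d=0\}$, all of whose points are maximizers for both normal directions.

For i), set $N:=N_k+m$ and suppose that $v$ is constant on more than $(N-1)^{2^{d-1}}$ points. Order these points by their first coordinate and apply the Erd\H{o}s--Szekeres theorem to each of the other coordinates. This produces a monotone set $K$ of $N$ points on which $v$ is constant. Let $F$ be the space of neutral sources on $K$, and $G$ the space of sources on $\supp Lu$. Then $v\in\A_k(G)$ is annihilated by $F$. In case ii) of Theorem~\ref{Rank} we are done. In case i), $F$ embeds into the dual of $\A_k(G)/\R$. Since $\dim F=N-1\geq\dim\A_k(G)/\R$, this embedding is onto, and $v$ is constant.

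For ii), let $r$ be large and $K:=\Z^d\cap B_r\cap\{x_d=0\}$. Then $|K|>N_k$ for some $k\geq c(d)r$, so some source $f\neq0$ on $K$ annihilates $\A_k$. It is radiating. Hence $u_f$ is harmonic outside $B_r$, has infinite support, and is $O(|x|^{1-d-k})$. Moreover, by Proposition~\ref{FiniteOrder} there is a harmonic function $v$ with $\la f,v\ra\neq0$, and no element of $\A_k$ agrees with $v$ on $B_r$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} P.~Antal and A.~Pisztora. On the chemical distance for supercritical Bernoulli percolation. \emph{Ann. Probab.}, 24, 1996.

\bibitem{AD} S.~Armstrong and P.~Dario. Elliptic regularity and quantitative homogenization on percolation clusters. \emph{Comm. Pure Appl. Math.}, 71, 2018. Numbering as in arXiv:1609.09431.

\bibitem{AKS} S.~Armstrong, T.~Kuusi, and C.~Smart. Large-scale analyticity and unique continuation for periodic elliptic equations. \emph{Comm. Pure Appl. Math.}, 76, 2023.

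\bibitem{AS} S.~Armstrong and C.~Smart. Quantitative stochastic homogenization of convex integral functionals. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 49, 2016.

\bibitem{AL} M.~Avellaneda and F.-H.~Lin. Un th\'eor\`eme de Liouville pour des \'equations elliptiques \`a coefficients p\'eriodiques. \emph{C. R. Acad. Sci. Paris S\'er. I Math.}, 309, 1989.

\bibitem{Barlow} M.~T.~Barlow. Random walks on supercritical percolation clusters. \emph{Ann. Probab.}, 32, 2004.

\bibitem{BGO} P.~Bella, A.~Giunti, and F.~Otto. Effective multipoles in random media. \emph{Comm. Partial Differential Equations}, 45, 2020.

\bibitem{BDKY} I.~Benjamini, H.~Duminil-Copin, G.~Kozma, and A.~Yadin. Disorder, entropy and harmonic functions. \emph{Ann. Probab.}, 43, 2015.

\bibitem{BCD} A.~Bou-Rabee, W.~Cooperman, and P.~Dario. Rigidity of harmonic functions on the supercritical percolation cluster. arXiv:2303.04736.

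\bibitem{BCG} A.~Bou-Rabee, W.~Cooperman, and S.~Ganguly. Unique continuation on planar graphs. arXiv:2309.13728.

\bibitem{BLMS} L.~Buhovsky, A.~Logunov, E.~Malinnikova, and M.~Sodin. A discrete harmonic function bounded on a large portion of $\Z^2$ is constant. \emph{Duke Math. J.}, 171, 2022.

\bibitem{FO} J.~Fischer and F.~Otto. A higher-order large-scale regularity theory for random elliptic operators. \emph{Comm. Partial Differential Equations}, 41, 2016.

\bibitem{GNO} A.~Gloria, S.~Neukamm, and F.~Otto. A regularity theory for random elliptic operators. \emph{Milan J. Math.}, 88, 2020.

\bibitem{GO} A.~Gloria and F.~Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.}, 39, 2011.

\bibitem{KV} P.~Kuchment and B.~Vainberg. On the structure of eigenfunctions corresponding to embedded eigenvalues of locally perturbed periodic graph operators. \emph{Comm. Math. Phys.}, 268, 2006.

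\bibitem{LS} F.~Lin and Z.~Shen. Nodal sets and doubling conditions in elliptic homogenization. \emph{Acta Math. Sin. (Engl. Ser.)}, 35, 2019.

\bibitem{Miller} K.~Miller. Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients. \emph{Arch. Rational Mech. Anal.}, 54, 1974.

\bibitem{PP} M.~D.~Penrose and A.~Pisztora. Large deviations for discrete and continuous percolation. \emph{Adv. in Appl. Probab.}, 28, 1996.

\bibitem{Shipman} S.~P.~Shipman. Eigenfunctions of unbounded support for embedded eigenvalues of locally perturbed periodic graph operators. \emph{Comm. Math. Phys.}, 332, 2014.

\end{thebibliography}

\end{document}
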